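\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title{The $C^\alpha$ regularity of uniformly parabolic equations along the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the De Giorgi--Nash theorem for $\partial_tu=\dv(A\nabla u)$, with bounded measurable $A$, on an arbitrary closed Ricci flow. The constants depend only on the dimension and the ellipticity; no curvature bound and no non-collapsing assumption is needed. The theorem fails for super Ricci flows, even flat ones.
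\end{abstract}

{\small keywords: Ricci flow, measurable coefficients, $C^\alpha$ regularity, Nash entropy}

\section{Introduction}

We study parabolic equations on a manifold whose metric moves by the Ricci flow. The basic example is the heat equation
\begin{equation}\label{heat}
\partial_tu=\Delta_{g_t}u,\qquad \partial_tg_t=-2\Ric_{g_t}.
\end{equation}
Hein and Naber \cite{HN} and Bamler \cite{B} showed that \eqref{heat} satisfies many of the estimates known under nonnegative Ricci curvature, although nothing is assumed about the curvature of $g_t$. Their proofs rest on the Bochner formula. They do not apply once the Laplacian is replaced by an operator with measurable coefficients.

On a fixed manifold with $\Ric\ge0$ such a replacement is harmless. Saloff-Coste \cite{SC} proved that the De Giorgi--Nash--Moser estimates hold there for every uniformly elliptic operator in divergence form, with constants depending only on the dimension and the ellipticity. To our knowledge it has been open whether the H\"older estimate has a counterpart along the Ricci flow, even for non-collapsed flows. We prove that it does, for all closed Ricci flows. We also show that it fails for super Ricci flows, $\partial_tg_t\ge-2\Ric$, which satisfy the same gradient, Poincar\'e and logarithmic Sobolev inequalities for the heat equation.

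Let $M$ be a closed connected manifold of dimension $n\ge2$ and $I$ an interval. On $M\times I$ we consider
\begin{equation}\label{L}
Lu\equiv\partial_tu-\dv_{g_t}\big(A(x,t)\nabla^{g_t}u\big)=0
\end{equation}
under two assumptions.

\medskip\noindent
$\mathbf{[H_1]}$: $(g_t)_{t\in I}$ is a smooth Ricci flow on $M$.

\medskip\noindent
$\mathbf{[H_2]}$: $A(x,t)$ is an endomorphism of $T_xM$, measurable in $(x,t)$ and not necessarily symmetric. For some $\Lambda\ge1$ and all $\xi\in T_xM$,
\[
\langle A\xi,\xi\rangle_{g_t}\ge\Lambda^{-1}|\xi|_{g_t}^2,\qquad |A\xi|_{g_t}\le\Lambda|\xi|_{g_t}.
\]

Our notation is that of \cite{B}. Let $R$ be the scalar curvature and $K(x,t;y,s)$ the fundamental solution of \eqref{heat}. For $p=(x,t)$ and $s<t$ put $d\nu_{p;s}=K(p;\cdot,s)\,dg_s$, and let $\nu_{p;t}=\delta_x$. These are probability measures. We write $W_s(p,p')$ for the $1$-Wasserstein distance between $\nu_{p;s}$ and $\nu_{p';s}$ in $(M,g_s)$. Parabolic cylinders are replaced by Bamler's backward $P^*$-neighborhoods
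\[
Q_r(p)=\{p'=(x',t'):\ t-r^2<t'\le t,\ \ W_{t-r^2}(p,p')<r\}.
\]
The set $Q_r(p)$ contains the ball $B_{g_t}(x,r)\times\{t\}$. On flat $\mathbb R^n$ it is comparable to the usual cylinder. Its measure $|Q_r(p)|$ is taken with respect to $dg_t\,dt$.

The methods of De Giorgi \cite{DG}, Nash \cite{N}, Moser \cite{M} and Kruzhkov \cite{Kr} extend to manifolds with volume doubling and a Poincar\'e inequality on balls. They also extend to moving metrics which stay comparable to a fixed model; see Y.~Wang \cite{YW} for the conical case. Under a bound on the scalar curvature, Bamler and Zhang \cite{BZ} constructed cut-off functions along the Ricci flow and proved mean value inequalities for \eqref{heat}. For a general Ricci flow there is a local Sobolev inequality \cite{CMZ}. However, these cut-off functions are not available, and neither a distance distortion estimate nor a pointwise lower bound for $K$ is expected to hold; see \cite[Section 1]{B}.

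We therefore integrate against $\nu_{p;s}$ and avoid balls. Testing a rough equation with the fundamental solution of a smooth model operator was used by Wang and Zhang \cite{WZ} for ultraparabolic equations; see also \cite{DH}. The main new step here is a universal bound for the relative entropy of the fundamental solution of $L$ with respect to $K$. It is a version of Nash's entropy and moment argument \cite{N} in which Bamler's pointed Nash entropy absorbs the collapsing.

Let $U$ be relatively open in $M\times(I\cap(-\infty,t_0])$. A function $u$ with $u,\nabla u\in L^2_{\rm loc}(U)$ is a \emph{weak solution} of \eqref{L} in $U$ if
\[
\iint\big(-u\,\partial_t\varphi+Ru\varphi+\langle A\nabla u,\nabla\varphi\rangle\big)\,dg_t\,dt=0
\]
for all smooth $\varphi$ with compact support in the interior of $U$. The classical theory makes $u$ H\"older continuous, with constants that depend on the flow and degenerate as a singularity is approached. Our main result removes this dependence.

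\begin{thm}\label{main}
Assume $\mathbf{[H_1]}$ and $\mathbf{[H_2]}$. There are $\alpha\in(0,1)$ and $C$, depending only on $n$ and $\Lambda$, with the following property. If $p=(x,t)$, $[t-2r^2,t]\subset I$ and $u$ is a weak solution of \eqref{L} in $Q_r(p)$, then
\begin{align}
\osc_{Q_\rho(p)}u&\le C\Big(\frac\rho r\Big)^{\alpha}\osc_{Q_r(p)}u\qquad(0<\rho\le r),\label{osc}\\
\sup_{Q_{r/2}(p)}|u|&\le\frac{C}{|Q_r(p)|}\int_{Q_r(p)}|u|.\label{mean}
\end{align}
In particular, for $(y,s)$ and $(y',s)$ in $Q_{r/4}(p)$,
\begin{equation}\label{holder}
|u(y,s)-u(y',s)|\le C\Big(\frac{d_{g_s}(y,y')}{r}\Big)^\alpha\frac1{|Q_r(p)|}\int_{Q_r(p)}|u|.
\end{equation}
\end{thm}

\begin{cor}\label{liou}
Let $I=(-\infty,t]$ and $p=(x,t)$. A weak solution of \eqref{L} on $M\times I$ with $\osc_{Q_r(p)}u=o(r^\alpha)$ as $r\to\infty$ is constant.
\end{cor}

Theorem \ref{main} follows from a comparison of $L$ with the heat operator. Let $P^A_{t,s}\varphi$ be the value at time $t$ of the solution of \eqref{L} on $M$ which equals $\varphi$ at time $s$. Put $P_{t,s}=P^{\Id}_{t,s}$, so that $P_{t,s}\varphi(x)=\int\varphi\,d\nu_{x,t;s}$.

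\begin{thm}\label{comp}
Assume $\mathbf{[H_1]}$ and $\mathbf{[H_2]}$, and put $\eps=1/(20\Lambda^2)$. There is $C_0=C_0(n,\Lambda)$ such that, if $s<t$ and $[2s-t,t]\subset I$, then for $\varphi\in C(M)$
\begin{align}
P^A_{t,s}\varphi&\le\log P_{t,s}(e^\varphi)+C_0,\label{ent}\\
\big(P_{t,s}(\varphi^\eps)\big)^{1/\eps}&\le C_0\,P^A_{t,s}\varphi\qquad\text{if }\varphi\ge0.\label{wh}
\end{align}
\end{thm}

Here \eqref{ent} is the dual form of the entropy bound, and \eqref{wh} is a weak Harnack inequality. The last theorem shows that no uniform modulus of continuity exists on super Ricci flows.

\begin{thm}\label{ex}
Let $n\ge2$ and $r\ge2$. There are a super Ricci flow $(g_t)_{t\le0}$ of flat metrics on the $n$-torus, a point $p=(x,0)$, a symmetric $A$ satisfying $\mathbf{[H_2]}$ with $\Lambda=60$, and a smooth solution $u$ of \eqref{L} in $Q_r(p)$ such that $|u|\le1$ and $\osc_{Q_2(p)}u\ge2\tanh\frac12$.
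\end{thm}

\section{Preliminaries and Known Results}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$ and $\Lambda$. Our statements are invariant under time translation and parabolic rescaling. We write $\Box=\partial_t-\Delta$ and $d_t=d_{g_t}$. Recall that $\partial_t\,dg_t=-R\,dg_t$, and that for smooth $v$
\begin{equation}\label{dual}
\frac d{ds}\int v(\cdot,s)\,d\nu_{p;s}=\int\Box v\,d\nu_{p;s}.
\end{equation}

For probability measures $\mu,\nu$ let $\cH(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$. This quantity is nonnegative and jointly convex, and
\begin{equation}\label{DV}
\int\varphi\,d\mu\le\cH(\mu|\nu)+\log\int e^\varphi\,d\nu.
\end{equation}
For a probability density $\omega$ on $(M,g_t)$ put
\[
S(\omega)=-\int\omega\log\omega\,dg_t,\qquad \cF(\omega)=\int\big(|\nabla\log\omega|^2+R\big)\omega\,dg_t.
\]
For $p=(x,t)$ and $s<t$ let $E_s(p)=S(K(p;\cdot,s))$. The pointed Nash entropy of \cite{HN,B} is $E_s(p)-\frac n2\log(4\pi e(t-s))$.

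The first lemma collects consequences of the Bochner formula.

\begin{lemma}\label{A}
Let $p=(x,t)$, $\tau=t-s>0$ and $\nu=\nu_{p;s}$.

{\rm(i)} \cite[Section 2]{B} The operator $P_{t,s}$ does not increase Lipschitz constants. The distance $W_s(p,p')$ is nondecreasing in $s$. If $0\le\varphi\le1$, then $|\nabla P_{t,s}\varphi|^2\le1/(2\tau)$.

{\rm(ii)} \cite{HN} For smooth $\varphi$, and for a smooth positive $h$ with $\int h\,d\nu=1$,
\[
\int\Big(\varphi-\int\varphi\,d\nu\Big)^2d\nu\le2\tau\int|\nabla\varphi|^2d\nu,\qquad
\cH(h\nu|\nu)\le\tau\int|\nabla\log h|^2h\,d\nu.
\]

{\rm(iii)} \cite{KS} For $y,z\in M$ we have $\cH(\nu_{y,t;s}|\nu_{z,t;s})\le d_t(y,z)^2/(4\tau)$.

{\rm(iv)} \cite[Section 3]{B} With $c_n=(n-1)\pi^2/2+4$ we have $\iint d_s^2\,d\nu\,d\nu\le c_n\tau$. Hence there is a point $z$, called a \emph{center} of $\nu$, with $\int d_s(z,\cdot)^2d\nu\le c_n\tau$.
\end{lemma}

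The last bound in (i) follows from $\Box(v^2+2(t-s)|\nabla v|^2)\le0$ for solutions $v$ of \eqref{heat}. Statement (iii) is the logarithmic Harnack inequality of \cite{KS} applied to the ratio of the two kernels.

By (ii) and Herbst's argument \cite{Le}, every $1$-Lipschitz function $\psi$ on $(M,g_s)$ with mean $m=\int\psi\,d\nu$ satisfies
\begin{equation}\label{herbst}
\log\int e^{\lambda\psi}d\nu\le\lambda m+\lambda^2\tau\qquad(\lambda\in\mathbb R).
\end{equation}
Take $\lambda=Z/(2\sqrt\tau)$ with $Z$ a standard normal variable, exponentiate and average over $Z$. This gives $\int e^{(\psi-m)^2/8\tau}d\nu\le\sqrt2$. Now let $\psi=d_s(z,\cdot)$ with $z$ a center. By \eqref{DV}, every probability measure $\mu$ satisfies
\begin{equation}\label{moment}
\int d_s(z,\cdot)^2d\mu\le16\tau\big(\cH(\mu|\nu)+1\big)+2c_n\tau.
\end{equation}

The next lemma uses the Ricci flow equation itself.

\begin{lemma}\label{Bl}
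If $[a,t]\subset I$, then $R(\cdot,t)\ge-n/(2(t-a))$. Moreover, let $p=(x,t)$ and $\tau=t-s>0$, and suppose $R\ge-\kappa$ on $M\times[s,t]$ with $\kappa\ge0$.

{\rm(i)} \cite{P}, \cite[Proposition 5.2]{B} Let $\omega_s$ be a positive solution of $-\partial_s\omega=\Delta\omega-R\omega$ with unit mass. Then $\frac d{ds}S(\omega_s)=-\cF(\omega_s)$, and $\cF(\omega_s)$ is nondecreasing in $s$. Also $\cF(K(p;\cdot,s))\le n/(2\tau)$. Consequently
\begin{equation}\label{scale}
E_s(p)\le E_{s'}(p)+\frac n2\log\frac{t-s}{t-s'}\qquad(s\le s'<t).
\end{equation}

{\rm(ii)} \cite[Theorem 5.9]{B} As a function of $p$, $E_s$ satisfies
\[
|\nabla E_s|^2\le\frac n{2\tau}+\kappa,\qquad 0\le\Box E_s\le\frac n{2\tau}.
\]

{\rm(iii)} \cite[Theorem 2.1]{KZ} If $[2s-t,t]\subset I$, then $f=-\log K(p;\cdot,s)$ satisfies
\[
2\Delta f-|\nabla f|^2+R\le\frac{3n}\tau.
\]
\end{lemma}

We also need some qualitative facts about $L$ on a fixed flow \cite{Ar,LSU}. For $\varphi\in C(M)$, the solution $P^A_{t,s}\varphi$ is continuous up to $t=s$. The operators $P^A_{t,s}$ are positive, preserve constants and satisfy the semigroup law. The conditions in $\mathbf{[H_2]}$ are convex, so $A$ is an a.e.\ limit of smooth $A_j$ satisfying $\mathbf{[H_2]}$. The energy estimate and the classical H\"older estimate then give $P^{A_j}_{t,s}\varphi\to P^A_{t,s}\varphi$ pointwise. It is therefore enough to prove Theorem \ref{comp} for smooth $A$.

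The maximum principle will be used in the following form. Let $\Sigma\subset M\times[s,t]$ be compact, and let $v$ be continuous near $\Sigma$ and a weak solution there after time $s$. Suppose that $v\le0$ on $\Sigma\cap(M\times\{s\})$ and on the boundary of $\Sigma$ relative to $M\times[s,t]$. Then $v\le0$ in $\Sigma$. This follows by testing with $(v-\delta)_+\mathbf 1_\Sigma$, $\delta>0$, and applying Gronwall's inequality.

Finally, $Q_r(p)$ is relatively open in the part of spacetime up to the time of $p$. Lemma \ref{A}(i) and the triangle inequality give
\begin{equation}\label{nest}
Q_\eta(p')\subset Q_{\rho+\eta}(p)\qquad\text{for }p'\in Q_\rho(p).
\end{equation}
For $\rho<r$, the set $Q_\rho(p)$ is relatively compact in $Q_r(p)$.

\section{Proof of the Main Theorems}

We first compare the entropy of an arbitrary density with the average of $E_s$. This leads to \eqref{ent}. A Hardy inequality and the logarithmic transformation then give \eqref{wh}. Together the two estimates reduce the oscillation of local solutions.

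The left inequality in the first lemma is a localized form of Perelman's logarithmic Sobolev inequality; compare \cite{CMZ}.

\begin{lemma}\label{two}
Let $\sigma=t-s>0$ and $R\ge-\kappa$ on $M\times[s,t]$. Let $d\mu=\omega\,dg_t$ and $\nu$ be probability measures with smooth positive densities. Then
\[
-\sigma\cF(\omega)\le S(\omega)-\int E_s(y,t)\,d\mu(y)\le\kappa\sigma+\int\cH(\nu_{y,t;s}|\nu)\,d\mu(y).
\]
The right inequality holds for every bounded probability density $\omega$.
\end{lemma}

\begin{proof}
Let $\omega_{s'}=\int K(y,t;\cdot,s')\,d\mu(y)$ and $d\bar\mu=\omega_s\,dg_s$. By Lemma \ref{Bl}(i),
\[
-\kappa\sigma\le S(\omega_s)-S(\omega)=\int_s^t\cF(\omega_{s'})\,ds'\le\sigma\cF(\omega).
\]
On the other hand, the definitions give
\[
S(\omega_s)-\int E_s(y,t)\,d\mu=\int\cH(\nu_{y,t;s}|\bar\mu)\,d\mu=\int\cH(\nu_{y,t;s}|\nu)\,d\mu-\cH(\bar\mu|\nu).
\]
This number lies between $0$ and $\int\cH(\nu_{y,t;s}|\nu)\,d\mu$. Subtracting gives both inequalities. The last assertion follows by approximation and bounded convergence.
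\end{proof}

The next lemma is the main step.

\begin{lemma}\label{key}
Let $A$ be smooth, $[-2,0]\subset I$ and $p=(x,0)$. Define the probability measure $\mu_\tau$ by $\int\varphi\,d\mu_\tau=P^A_{0,-\tau}\varphi(x)$. Put $N=256\Lambda^3$. Then
\[
\cH(\mu_\tau|\nu_{p;-\tau})\le C\qquad\text{for }0<\tau\le1/N.
\]
\end{lemma}

\begin{proof}
On $M\times[-1,0]$ we have $R\ge-\kappa$ with $\kappa=n/2$. Write $d\mu_\tau=k\,dg_{-\tau}$ and $K=K(p;\cdot,-\tau)$. The density $k$ is smooth and positive, and
\[
\partial_\tau k=\dv(A^T\nabla k)-Rk,\qquad \partial_\tau K=\Delta K-RK.
\]
Put $h=k/K$ and
\[
S(\tau)=S(k),\qquad H(\tau)=\int\log h\,d\mu_\tau,\qquad J(\tau)=\cF(k)+\kappa\ge\int|\nabla\log k|^2d\mu_\tau.
\]
We shall bound
\[
B=\sup_{0<\tau\le1/N}\int_{\tau/2}^\tau J(\tau')\,d\tau'.
\]

\emph{Step 1: $B$ is finite.} Integration by parts gives
\begin{equation}\label{S}
S'=\int\big(\langle A\nabla\log k,\nabla\log k\rangle+R\big)d\mu_\tau\ge\frac J\Lambda-\kappa.
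\end{equation}
For $\tau\le1$, both $k$ and $K$ satisfy the classical two-sided Gaussian bounds, with constants that depend on the flow and on $A$. These bounds show that $H(\tau)$ and $S(\tau)-\frac n2\log\tau$ are bounded on $(0,1]$. Hence $B<\infty$ by \eqref{S}. Only this finiteness, and the boundedness of $H$, will be used.

\emph{Step 2: $B$ controls $H$.} The terms containing $R$ cancel in $H'$, and
\begin{align*}
H'&=-\int\langle A^T\nabla\log k-\nabla\log K,\nabla\log h\rangle\,d\mu_\tau\\
&=-\int|\nabla\log h|^2d\mu_\tau+\int\langle(\Id-A^T)\nabla\log k,\nabla\log h\rangle\,d\mu_\tau.
\end{align*}
Since $|\Id-A^T|\le2\Lambda$, Young's inequality and Lemma \ref{A}(ii) give
\[
H'\le-\frac12\int|\nabla\log h|^2d\mu_\tau+2\Lambda^2J\le-\frac H{2\tau}+2\Lambda^2J.
\]
Thus $(\sqrt\tau H)'\le2\Lambda^2\sqrt\tau J$. We integrate from $0$ over dyadic intervals and obtain
\begin{equation}\label{HB}
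H(\tau)\le2\Lambda^2B\sum_{j\ge0}2^{-j/2}\le8\Lambda^2B\qquad(0<\tau\le1/N).
\end{equation}

\emph{Step 3: a renormalized entropy.} Fix $\tau_0\le1/N$ and put $s=-N\tau_0\ge-1$. For $\tau\in[\tau_0/4,\tau_0]$ let $\sigma=N\tau_0-\tau$, so that
\[
\tau_0\le N\tau_0/2\le\sigma\le N\tau_0\le1.
\]
Define
\[
D(\tau)=S(\tau)-\int E_s(\cdot,-\tau)\,d\mu_\tau.
\]
By Lemma \ref{Bl}(ii), $\Box E_s\ge0$ and $|\nabla E_s|^2\le n/\sigma\le n/\tau_0$ at time $-\tau$. Therefore
\begin{align*}
\frac d{d\tau}\int E_s\,d\mu_\tau&=-\int\Box E_s\,d\mu_\tau+\int\langle(\Id-A^T)\nabla\log k,\nabla E_s\rangle\,d\mu_\tau\\
&\le2\Lambda\sqrt{nJ/\tau_0}\le\frac J{2\Lambda}+\frac{2n\Lambda^3}{\tau_0}.
\end{align*}
Together with \eqref{S} this gives
\begin{equation}\label{D1}
D'\ge\frac J{2\Lambda}-\frac C{\tau_0}.
\end{equation}

For an upper bound on $D$, let $z$ be a center of $\nu_{p;-\tau_0}$. Apply Lemma \ref{two} at time $-\tau_0$ with $\nu=\nu_{z,-\tau_0;s}$. By Lemma \ref{A}(iii), \eqref{moment} and \eqref{HB},
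\begin{equation}\label{D2}
D(\tau_0)\le\kappa+\frac1{2N\tau_0}\int d_{-\tau_0}(z,\cdot)^2d\mu_{\tau_0}\le\frac{64\Lambda^2}NB+C=\frac B{4\Lambda}+C.
\end{equation}

For a lower bound, put $\sigma'=\tau_0/(1+\tau_0J(\tau))\le\sigma$. Lemma \ref{two} on the interval $[-\tau-\sigma',-\tau]$ gives
\[
S(\tau)-\int E_{-\tau-\sigma'}(\cdot,-\tau)\,d\mu_\tau\ge-\sigma'J(\tau)\ge-1.
\]
By \eqref{scale} and $\sigma\le N\tau_0$,
\begin{equation}\label{D3}
D(\tau)\ge-1-\frac n2\log\big(N(1+\tau_0J(\tau))\big).
\end{equation}

\emph{Step 4: conclusion.} By the definition of $B$, there is $\tau_1\in[\tau_0/4,\tau_0/2]$ with $\tau_0J(\tau_1)\le4B$. Integrate \eqref{D1} from $\tau_1$ to $\tau_0$, and use \eqref{D2}, \eqref{D3} and $J\ge0$:
\[
\frac1{2\Lambda}\int_{\tau_0/2}^{\tau_0}J\le\frac B{4\Lambda}+\frac n2\log(1+4B)+C.
\]
The supremum over $\tau_0$ gives $B\le\frac12B+n\Lambda\log(1+4B)+C$. Since $B$ is finite, $B\le C$. The lemma now follows from \eqref{HB}.
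\end{proof}

To test the equation against $K$ we need to control $\nabla\log K$. The following Hardy inequality does this.

\begin{lemma}\label{hardy}
Let $p=(x,t)$, $\tau=t-s>0$ and $[2s-t,t]\subset I$. If $\pi=h\nu_{p;s}$ is a probability measure with $h$ smooth and positive, then
\[
\int|\nabla\log K(p;\cdot,s)|^2d\pi\le4\int|\nabla\log h|^2d\pi+\frac{7n}\tau.
\]
\end{lemma}

\begin{proof}
Integrate Lemma \ref{Bl}(iii) against $d\pi=he^{-f}dg_s$. Since $R(\cdot,s)\ge-n/(2\tau)$,
\begin{align*}
\frac{3n}\tau&\ge\int\big(|\nabla f|^2-2\langle\nabla f,\nabla\log h\rangle+R\big)d\pi\\
&\ge\frac12\int|\nabla f|^2d\pi-2\int|\nabla\log h|^2d\pi-\frac n{2\tau}.\qedhere
\end{align*}
\end{proof}

We next pass from a positive to a negative power of a solution, as in Moser's proof. We do so by varying the exponent in time, as in the proof of hypercontractivity \cite{G}.

\begin{lemma}\label{cross}
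Let $A$ be smooth, $p=(x,t)$, $s<t$, $[2s-t,t]\subset I$ and $m=(s+t)/2$. Every smooth positive solution $u$ of \eqref{L} on $M\times[s,t]$ satisfies
\[
\Big(\int u(\cdot,s)^\eps d\nu_{p;s}\Big)^{1/\eps}\le C\Big(\int u(\cdot,m)^{-\eps}d\nu_{p;m}\Big)^{-1/\eps}.
\]
\end{lemma}

\begin{proof}
The function $v=\log u$ satisfies $\partial_tv=\dv(A\nabla v)+\langle A\nabla v,\nabla v\rangle$. For $s'\in[s,m]$ and $|q|\le\eps$, let $\tau=t-s'$ and $\nu=\nu_{p;s'}$, and put
\[
Z(s',q)=\frac1q\log\int e^{qv}d\nu,\qquad d\pi=\frac{e^{qv}d\nu}{\int e^{qv}d\nu},\qquad X=\int|\nabla v|^2d\pi.
\]
With $Z(s',0)=\int v\,d\nu$, the function $Z$ is smooth. By \eqref{dual} and integration by parts,
\begin{align*}
\partial_{s'}Z&=\int\Big(\dv\big((A-\Id)\nabla v\big)+\langle A\nabla v,\nabla v\rangle-q|\nabla v|^2\Big)d\pi\\
&=\int\Big((1-q)\langle A\nabla v,\nabla v\rangle-\langle(A-\Id)\nabla v,\nabla\log K\rangle\Big)d\pi.
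\end{align*}
Lemma \ref{hardy} gives $\int|\nabla\log K|^2d\pi\le4q^2X+7n/\tau$. By the choice of $\eps$ we have $(1-q)/\Lambda-4\Lambda|q|\ge3/(4\Lambda)$. Hence
\[
\partial_{s'}Z\ge\frac{3X}{4\Lambda}-2\Lambda\sqrt{7nX/\tau}\ge\frac X{2\Lambda}-\frac C\tau.
\]
By Lemma \ref{A}(ii), and by continuity at $q=0$,
\[
\partial_qZ=q^{-2}\cH(\pi|\nu)\le\tau X.
\]
Let $q(s')$ be affine with $q(s)=\eps$ and $q(m)=-\eps$. Its slope is $-4\eps/(t-s)$. Since $(t-s)/2\le\tau\le t-s$ and $4\eps\le1/(2\Lambda)$,
\[
\frac d{ds'}Z(s',q(s'))\ge\Big(\frac1{2\Lambda}-4\eps\Big)X-\frac C\tau\ge-\frac C{t-s}.
\]
Thus $Z(m,-\eps)\ge Z(s,\eps)-C$, which is the claim.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{comp}]
We may assume that $A$ is smooth. Divide $[s,t]$ into $\lceil2N\rceil$ equal intervals $[t_j,t_{j+1}]$. The flow exists for a time $t-s$ before each $t_{j+1}$. After rescaling, Lemma \ref{key} and \eqref{DV} give
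\[
P^A_{t_{j+1},t_j}\psi\le\log P_{t_{j+1},t_j}(e^\psi)+C\qquad(\psi\in C(M)).
\]
Apply this with $\psi=\log P_{t_j,s}(e^\varphi)$. By induction, $P^A_{t_j,s}\varphi\le\log P_{t_j,s}(e^\varphi)+jC$. This proves \eqref{ent}.

For \eqref{wh} we may assume that $\varphi$ is smooth and positive. Let $u=P^A_{\cdot,s}\varphi$ and $m=(s+t)/2$. Use Jensen's inequality, and then \eqref{ent} on $[m,t]$ for the function $-\eps\log u(\cdot,m)$:
\[
\log u(\cdot,t)\ge P^A_{t,m}\log u(\cdot,m)\ge-\frac1\eps\log P_{t,m}\big(u(\cdot,m)^{-\eps}\big)-C.
\]
Lemma \ref{cross} completes the proof.
\end{proof}

We now localize. A global solution of \eqref{L} serves as a barrier, so no cut-off function is needed.

\begin{lemma}\label{decay}
There are $N_1\ge2$ and $\gamma\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. If $p=(x,t)$, $[t-N_1^2r^2,t]\subset I$ and $u$ is a bounded weak solution in $Q_{N_1r}(p)$, then
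\[
\osc_{Q_{r/4}(p)}u\le\gamma\osc_{Q_{N_1r}(p)}u.
\]
\end{lemma}

\begin{proof}
We may assume $t=0$, $r=1$ and $0\le u\le1$.

First consider a global solution $w=P^A_{\cdot,-1}\varphi$ with $0\le\varphi\le1$. Replacing $\varphi$ by $1-\varphi$ if necessary, we may assume $\int\varphi\,d\nu_{p;-1}\ge1/2$. By Lemma \ref{A}(i), the function $P_{-1/16,-1}\varphi$ is $1$-Lipschitz. Hence $\int\varphi\,d\nu_{p';-1}\ge1/4$ for all $p'\in Q_{1/4}(p)$. Since $\varphi^\eps\ge\varphi$, \eqref{wh} gives $w(p')\ge c_0:=C_0^{-1}4^{-1/\eps}$. Thus
\begin{equation}\label{glob}
\osc_{Q_{1/4}(p)}w\le1-c_0.
\end{equation}

Next let $z$ be a center of $\nu_{p;-1}$, and put
\[
\psi_0=d_{-1}(z,\cdot),\qquad\psi=P_{\cdot,-1}\psi_0,\qquad b=P^A_{\cdot,-1}\psi_0\ge0.
\]
By \eqref{ent} for $\pm\psi_0$ and by \eqref{herbst},
\begin{equation}\label{barrier}
|b-\psi|\le C_1:=C_0+1\qquad\text{on }M\times[-1,0].
\end{equation}
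We have $\psi(p)\le\sqrt{c_n}$. For $p'\in M\times[-1,0]$ we also have
\[
\psi(p')-\psi(p)\le W_{-1}(p,p')\le\psi(p')+\psi(p).
\]
Choose $N_0>C_1+\sqrt{c_n}+1$ so large that
\[
\frac{\sqrt{c_n}+1+C_1}{N_0-C_1}\le\frac{c_0}4,
\]
and put $N_1=N_0+\sqrt{c_n}+1$. The compact set $\Sigma=\{\psi\le N_0\}\subset M\times[-1,0]$ then satisfies
\[
Q_{1/4}(p)\subset\{\psi\le\sqrt{c_n}+1\}\subset\Sigma\subset Q_{N_1}(p).
\]

Let $\varphi:M\to[0,1]$ be a continuous function which agrees with $u(\cdot,-1)$ on the initial slice of $\Sigma$, and let $w=P^A_{\cdot,-1}\varphi$. On the relative boundary of $\Sigma$ we have $\psi=N_0$, so $b\ge N_0-C_1$ there by \eqref{barrier}. The maximum principle gives
\[
|u-w|\le\frac b{N_0-C_1}\qquad\text{in }\Sigma.
\]
On $Q_{1/4}(p)$ the right side is at most $c_0/4$, again by \eqref{barrier}. By \eqref{glob}, the lemma holds with $\gamma=1-c_0/2$.
\end{proof}

The last lemma compares the volumes of $P^*$-neighborhoods. Bounds of this kind are due to Bamler \cite[Sections 6 and 9]{B}. We include a short proof of the form we need.

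\begin{lemma}\label{vol}
If $p=(x,t)$, $[t-2r^2,t]\subset I$, $p'\in Q_r(p)$ and $0<\eta\le r/2$, then
\[
|Q_\eta(p')|\ge c\,(\eta/r)^{n+2}|Q_r(p)|.
\]
\end{lemma}

\begin{proof}
Let $t=0$, $r=1$ and $s=-3/2$. Then $R\ge-n$ on $M\times[s,0]$. By Lemma \ref{Bl}(ii), $|\nabla E_s|^2\le2n$ and $0\le\Box E_s\le n$ on $M\times[-1,0]$. By \eqref{dual}, for every $p'\in Q_1(p)$ the value $E_s(p')$ differs from $\int E_s(\cdot,-1)\,d\nu_{p';-1}$ by at most $n$. Since $W_{-1}(p,p')<1$, it follows that
\begin{equation}\label{EE}
|E_s(p')-E_s(p)|\le C.
\end{equation}

The centers of $\nu_{p;-1}$ and $\nu_{p';-1}$ are at distance at most $1+2\sqrt{c_n}$. By the convexity of $\cH$ and Lemma \ref{A}(iii),(iv),
\[
\cH(\nu_{p';s}|\nu_{p;s})\le\frac12\iint d_{-1}^2\,d\nu_{p';-1}\,d\nu_{p;-1}\le C.
\]
Apply the right inequality of Lemma \ref{two} with $\nu=\nu_{p;s}$ and with $\mu$ the normalized volume of a nonempty time slice of $Q_1(p)$. It shows that the logarithm of the volume of the slice is at most $E_s(p)+C$. Hence
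\begin{equation}\label{upper}
|Q_1(p)|\le Ce^{E_s(p)}.
\end{equation}

Now let $p'=(x',t')\in Q_1(p)$ and $0<\sigma\le\eta^2/(4c_n)$. Put $s'=t'-\sigma$, $\nu=\nu_{p';s'}$ and
\[
\Omega=\Big\{y:\int d_{s'}(y,\cdot)\,d\nu<\eta\Big\}.
\]
Then $\Omega\times\{s'\}\subset Q_\eta(p')$ by Lemma \ref{A}(i). Also $\nu(\Omega)\ge1/2$, by Lemma \ref{A}(iv) and Markov's inequality.

Under $\nu$, the function $\log K(p';\cdot,s')$ has mean $-E_{s'}(p')$. By Lemmas \ref{A}(ii) and \ref{Bl}(i), its variance is at most $2\sigma(\frac n{2\sigma}+n)\le3n$. So by Chebyshev's inequality, $K(p';\cdot,s')\le Ce^{-E_{s'}(p')}$ outside a set of $\nu$-measure at most $1/4$. With \eqref{scale} and \eqref{EE} we get
\[
|\Omega|_{g_{s'}}\ge ce^{E_{s'}(p')}\ge c\,\sigma^{n/2}e^{E_s(p)}.
\]
Integrate in $\sigma$ and compare with \eqref{upper}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} and Corollary \ref{liou}]
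Choose $\alpha\in(0,1)$ with $\gamma\le(4N_1)^{-\alpha}$. Iterating Lemma \ref{decay} along the radii $(4N_1)^{-j}r$ gives \eqref{osc}.

For \eqref{mean}, let $r=1$ and let $a$ be the mean of $|u|$ over $Q_1(p)$. The function $\Theta(\rho)=\sup_{Q_\rho(p)}|u|$ is finite for $\rho<1$. Let $1/2\le\rho<\rho'\le3/4$ and $p'\in Q_\rho(p)$. By \eqref{nest}, $Q_{\rho'-\rho}(p')\subset Q_{\rho'}(p)$. By \eqref{osc}, there is $\delta=\delta(n,\Lambda)\in(0,1)$ such that $\eta=\delta(\rho'-\rho)$ satisfies
\[
\osc_{Q_\eta(p')}u\le\tfrac12\Theta(\rho').
\]
Hence $|u(p')|$ is at most $\frac12\Theta(\rho')$ plus the mean of $|u|$ over $Q_\eta(p')$. Lemma \ref{vol} gives
\[
\Theta(\rho)\le\tfrac12\Theta(\rho')+C(\rho'-\rho)^{-n-2}a.
\]
Iterate along $\rho_j=\frac34-\frac14\beta^j$, where $\beta\in(0,1)$ satisfies $\beta^{n+2}=\frac34$. This yields $\Theta(1/2)\le Ca$, which is \eqref{mean}.

If $d_s(y,y')\ge r/4$, then \eqref{holder} follows from \eqref{mean}. Otherwise, $(y',s)\in Q_\rho(y,s)$ for all $\rho\in(d_s(y,y'),r/4]$, and $Q_{r/4}(y,s)\subset Q_{r/2}(p)$. So \eqref{holder} follows from \eqref{osc} at $(y,s)$ together with \eqref{mean}.

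For the corollary, let $r\to\infty$ in \eqref{osc}. The sets $Q_\rho(p)$ exhaust $M\times I$ by Lemma \ref{A}(i).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ex}]
We first construct a bounded nonconstant solution of
\begin{equation}\label{stat}
\dv(A\nabla U)=yU_y\qquad\text{on }\mathbb R^2=\{(\xi,y)\}.
\end{equation}
Let $V(\xi,T)$ be the bounded solution of $V_T=V_{\xi\xi}$ with $V(\xi,0)=\tanh(\xi/2)$. The inequalities
\[
|V|\le1,\qquad V_\xi>0,\qquad|V_{\xi\xi}|\le V_\xi,\qquad|V_{\xi\xi\xi}|\le V_\xi
\]
hold at $T=0$, and hence for all $T\ge0$. Put $T(y)=\frac12\log(1+y^2)$ and $U(\xi,y)=V(\xi,T(y))$. With $V$ and its derivatives evaluated at $(\xi,T(y))$, define
\[
F=\Big(yT'V_\xi+\tfrac13\partial_y(V_\xi\arctan y),\ -\tfrac13V_{\xi\xi}\arctan y\Big).
\]
Then $\dv F=yT'V_{\xi\xi}=yU_y$. Since $0\le y\arctan y\le y^2$,
\[
\langle F,\nabla U\rangle=\frac{(y^2+\frac13)V_\xi^2+\frac13y\arctan y\,(V_\xi V_{\xi\xi\xi}-V_{\xi\xi}^2)}{1+y^2}\ge\frac13V_\xi^2.
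\]
Moreover $V_\xi^2\le|\nabla U|^2\le\frac54V_\xi^2$ and $|F|\le2V_\xi$. The smooth symmetric matrix
\[
A=\frac{F\otimes F}{\langle F,\nabla U\rangle}+\Id-\frac{\nabla U\otimes\nabla U}{|\nabla U|^2}
\]
satisfies $A\nabla U=F$, so \eqref{stat} holds. Its trace is at most $16$, and its determinant is $\langle F,\nabla U\rangle/|\nabla U|^2\ge4/15$. Thus its eigenvalues lie in $[1/60,16]$.

On $(\mathbb R/\ell\mathbb Z)^n$ consider the flat metrics
\[
g_t=dx_1^2+e^{2t}dx_2^2+dx_3^2+\dots+dx_n^2.
\]
They form a super Ricci flow, because $\partial_tg_t\ge0$. Let $p=(0,0)$. For $p'=(x',t')$ with $-r^2<t'\le0$, the measure $\nu_{p';-r^2}$ is the projection of a Gaussian centered at $x'$. Its standard deviation in the metric $g_{-r^2}$ is at most $Cr$. Hence $d_{-r^2}(0,x')\le Cr$ for $p'\in Q_r(p)$, with $C$ independent of $\ell$.

For $\ell$ large, $Q_r(p)$ therefore lies in the chart $\{|x_i|<\ell/4\}$. In this chart put $u(x,t)=U(x_1,e^tx_2)$. Let $A$ act as above in the Euclidean coordinates $(\xi,y)=(x_1,e^tx_2)$. Let it be the identity in the other directions and outside the chart. Since $\partial_tu=yU_y$, equation \eqref{stat} says that $Lu=0$. We have $|u|\le1$. The points $(\pm1,0,\dots,0)$ at time $0$ belong to $Q_2(p)$, and $u=\pm\tanh\frac12$ there.
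\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} D. G. Aronson, {\it Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa (3) 22 (1968), 607--694.

\bibitem{B} R. H. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{BZ} R. H. Bamler and Q. S. Zhang, {\it Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017), 396--450.

\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, {\it A local Sobolev inequality on Ricci flows}, J. Funct. Anal. 285 (2023).

\bibitem{DG} E. De Giorgi, {\it Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino (3) 3 (1957), 25--43.

\bibitem{DH} H. Dietert and J. Hirsch, {\it Regularity for rough hypoelliptic equations}, arXiv preprint, 2022.

\bibitem{G} L. Gross, {\it Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

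\bibitem{HN} H.-J. Hein and A. Naber, {\it New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014), 1543--1561.

\bibitem{KS} E. Kopfer and K.-T. Sturm, {\it Functional inequalities for the heat flow on time-dependent metric measure spaces}, arXiv:1907.06184.

\bibitem{Kr} S. N. Kruzhkov, {\it A priori bounds and some properties of solutions of elliptic and parabolic equations}, Mat. Sb. 65 (1964), 522--570.

\bibitem{KZ} S. Kuang and Q. S. Zhang, {\it A gradient estimate for all positive solutions of the conjugate heat equation under Ricci flow}, arXiv:math/0611298.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, {\it Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Le} M. Ledoux, {\it The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

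\bibitem{M} J. Moser, {\it A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{N} J. Nash, {\it Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

\bibitem{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SC} L. Saloff-Coste, {\it Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem{WZ} W. Wang and L. Zhang, {\it The $C^\alpha$ regularity of a class of hypoelliptic ultraparabolic equations}, arXiv preprint, 2008.

\bibitem{YW} Y. Wang, {\it Remarks on the H\"older-continuity of solutions to parabolic equations with conic singularities}, arXiv:1605.01494.

\end{thebibliography}
\end{document}
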